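# Multiphase high-frequency solutions to the Maxwell–Dirac equations and the Vlasov–Maxwell limit for pure states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the semiclassical limit of the Maxwell–Dirac equations in (3+1)-dimensional Minkowski spacetime, for a single spinor field and without regularizing the coupling. To any smooth solution of the relativistic Vlasov–Maxwell system on $[0,T]$ with compactly supported distribution function, we attach a sum of wave packets with independent random phases. Except for a set of phases of probability at most $e^{-c/\sqrt h}$, the Maxwell–Dirac solution with these data exists on $[0,T]$. Its electromagnetic field and its Wigner transform converge to the given solution at the rate $h^{1-\varepsilon}$. No smallness or symmetry is assumed, and caustics are allowed. The spinor tends weakly to zero, so the Vlasov matter is produced entirely by backreaction.

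## 1. Introduction

This article concerns the limit $h\to0$ in the Maxwell–Dirac (MD) equations in Lorenz gauge,

$$
\begin{cases}
ih\partial_t\psi=H_A\psi:=\alpha\cdot(-ih\nabla-\mathbf A)\psi+\beta\psi+A_0\psi,\\
\Box A_\mu=J_\mu[\psi]:=\psi^*\alpha_\mu\psi,\qquad \partial_tA_0+\operatorname{div}\mathbf A=0 .
\end{cases}\tag{1.1}
$$

Here $\psi$ takes values in $\mathbb C^4$, $A=(A_0,\mathbf A)$ is real, $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ and $\beta$ are the Dirac matrices, $\alpha_0=I$ and $\Box=\partial_t^2-\Delta$. The fields are $E=-\nabla A_0-\partial_t\mathbf A$ and $B=\operatorname{curl}\mathbf A$.

The expected limit is the relativistic Vlasov–Maxwell (RVM) system. In terms of a Lorenz potential $A^{\rm cl}$ and its fields, and with $v=p/\sqrt{1+|p|^2}$, it reads

$$
\partial_tf+v\cdot\nabla_xf+(E^{\rm cl}+v\times B^{\rm cl})\cdot\nabla_pf=0,\qquad
\Box A^{\rm cl}=J^{\rm cl}:=\int(1,v)f\,dp.\tag{1.2}
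$$

System (1.1) describes a *pure state*, that is, one wave function. We ask whether a pure state can follow a solution of (1.2) whose velocities are spread out. The known derivations of three-dimensional Vlasov equations with singular forces start from mixed states. The known results for pure states in three dimensions have one velocity at each point and stop at the first caustic.

We answer the question positively. Our data are superpositions of plane phases $u_j=p_j\cdot x$,

$$
\psi(0)=\sum_jg_j\varphi_j,\qquad \varphi_j=a_je^{iu_j/h},\qquad |g_j|=1,\tag{1.3}
$$

whose number tends to infinity. In rough form, the two results are the following (see Section 3).

**Theorem 1.1.** *Take a smooth solution of RVM on $[0,T]$ with $f$ compactly supported. For all but an exponentially small proportion of the choices of $(g_j)$, the solution of MD issued from (1.3) exists on $[0,T]$ and converges to it.*

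**Theorem 1.2.** *Every such solution of RVM is the backreaction of a sequence of exact solutions of MD whose spinors tend weakly to zero.*

### 1.1 Geometric optics and backreaction

The current of (1.3) splits as

$$
J_\mu[\psi]=\underbrace{\sum_j\varphi_j^*\alpha_\mu\varphi_j}_{\text{backreaction}}+\underbrace{\sum_{j\ne j'}\bar g_jg_{j'}\,\varphi_j^*\alpha_\mu\varphi_{j'}}_{\text{interference}} .
$$

Both sums are of order one. We treat them with the strategy introduced by Salvi [Sa1] for the massless Klein–Gordon–Maxwell equations, which has three parts.

- The diagonal sum goes into the background. Non-resonant interference is made small by inverting $\Box$ explicitly.
- The approximation stops at first order. The dangerous product of the error with the main wave is cut by a frequency projector. Its low part joins the transport of the wave, and its high part stays in the equation for the error.
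- Products of two errors are controlled by Strichartz estimates.

In [Sa1] there are finitely many phases, and the rays do not feel the field. Here the Lorentz force acts at leading order, so an error in the potential is amplified by $1/h$. The low-frequency error therefore changes the propagator substantially, and it depends on the phases $g_j$ that are being propagated.

We remove this dependence by replacing the low-frequency potential with an element of a finite set. Concentration of measure then handles all elements of that set at once. A velocity-averaging estimate for the random wave supplies the gain needed at high frequencies.

### 1.2 Comparison with the literature

For the Schrödinger–Poisson system, the limit of mixed states is due to Lions–Paul [LP] and Markowich–Mauser [MM], with strong rates in [LS]. The obstacle for pure states is discussed in [Ma]. They are treated in dimension one in [ZZM], and for monokinetic data in [AC, GP]. Related recent works are [BEH, CY].

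With Maxwell coupling, the linear Dirac equation is covered by [GMMP]. Derivations of Vlasov–Maxwell for mixed states with extended, hence regularized, charges are given in [LeS, GLMMS]. Monokinetic limits are studied in [SM, Sa2, BP]. To our knowledge, no earlier result obtains a general solution of (1.2) from pure states.

Encoding a distribution function in one wave function by random phases was proposed by Widrow–Kaiser [WK] for Schrödinger–Poisson, and tested numerically in [Mo]. Theorem 1.2 is an analogue of the reverse Burnett problem of general relativity [HL].

Several tools are borrowed:

- The gauge-covariant two-point function is that of [BGR].
- Proposition 4.4 is a quantum form of the non-resonant smoothing of [GS, BGP].
- Lemma 8.3 is an averaging lemma in the spirit of [GLPS].
- Placing a random low-frequency potential in the propagator is reminiscent of [DNY].

We do not claim convergence for every choice of the phases, nor for every pure state with the right initial Wigner measure.

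### 1.3 Outline of the paper

Section 2 contains the notation and the ansatz, and Section 3 the theorems. Section 4 constructs the first-order approximation. Section 5 selects the phases. Section 6 is the bootstrap, and Section 7 concludes. The linear estimates are proved in the Appendix.

## 2. Notations and definitions

### 2.1 General notations

We write $\langle p\rangle=\sqrt{1+|p|^2}$, $D=-i\nabla$, $\partial=(\partial_t,\nabla)$ and

$$
H(p)=\alpha\cdot p+\beta,\qquad \Pi_\pm(p)=\tfrac12\big(1\pm H(p)/\langle p\rangle\big),\qquad \alpha[A]=A_0-\alpha\cdot\mathbf A .
$$

The spaces $H^n_h$ and $W^{n,\infty}_h$ are the Sobolev spaces built on $h\nabla$. The propagator $U_A(t,s)$ of $H_A$ is unitary and propagates supports at speed one. It is bounded on $H^n_h$ when $\nabla A$ is bounded in $L^1_tW^{n-1,\infty}_h$.

For dyadic $K\geq1$, $P_K$ is the Littlewood–Paley projector in $x$, and

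$$
\|F\|_{K,r}=\|P_KF\|_{L^2_tL^r_x}+K^{-1}\|P_K\partial_tF\|_{L^2_tL^r_x}.
$$

We denote by $\Box_s^{-1}J$ the solution of $\Box F=1_{t>s}J$ that vanishes for $t<s$. The operator $\mathrm{Av}_K$ averages in time over the consecutive intervals of length $\ell_K=(h/K)^{1/2}$.

### 2.2 Parameters

Let $n_0$ be the absolute constant of Lemma 8.2 and let $M=\max(80,n_0+13)$. Let $N$ be the number of derivatives of the potential used in the Appendix; it depends only on $M$. We choose, in this order,

$$
\kappa=\frac1{100N},\qquad\theta=\frac{\kappa}{100M},\qquad 0<\sigma\le\frac\theta{100},\qquad 0<\delta\ll\sigma,\qquad M'\ge2M+\frac{10}\delta .
$$

Up to rounding to dyadic numbers, we set

$$
K_0=h^{-\kappa},\qquad K_1=h^{-1/2+2\sigma},\qquad K_2=h^{-1-\theta}.
$$

Constants in $\lesssim$ do not depend on $h$, which is always small enough. The notation $X\lessapprox Y$ means $X\lesssim h^{-C\delta}Y$, with $C$ independent of $\delta$ and $\sigma$.

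### 2.3 Initial ansatz

Fix a smooth solution $(f,A^{\rm cl})$ of (1.2) on $[0,T]\times\mathbb R^3$ with $0\le f_0=f(0)\in C_c^\infty(\mathbb R^6)$. Then $f$ has compact support. Every smooth electromagnetic field solving Maxwell's equations has a smooth Lorenz potential, so the use of $A^{\rm cl}$ is no restriction.

Fix a real even function $\zeta\in C_c^\infty(\mathbb R^3)$ with $\|\zeta\|_{L^2}=1$, and an orthonormal basis $(e_r)$ of $\mathbb C^4$.

**Definition 2.1.** For $j=(q,p,r)\in h\mathbb Z^3\times h\mathbb Z^3\times\{1,\dots,4\}$ and $\pi=p-\mathbf A^{\rm cl}(0,q)$, let

$$
\varphi_j(x)=h^{9/4}\sqrt{\tfrac12f_0(q,\pi)}\;\zeta\Big(\frac{x-q}{\sqrt h}\Big)e^{ip\cdot x/h}\,\Pi_+(\pi)e_r .
$$

Finitely many $\varphi_j$ are non-zero. We set $\Phi g=\sum g_j\varphi_j$ and $\gamma_0=\Phi\Phi^*$. The $g_j$ are independent and uniform on the unit circle. Writing $A=A^{\rm cl}+Z$, the data for (1.1) are

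$$
\psi(0)=\Phi g,\quad Z_0(0)=(-\Delta)^{-1}\big(|\psi(0)|^2-J_0^{\rm cl}(0)\big),\quad \mathbf Z(0)=0,\quad\partial_tZ(0)=0.\tag{2.1}
$$

These data satisfy the Gauss law and the Lorenz condition. The gauge therefore propagates, by conservation of charge.

Let $\chi\in C_c^\infty(\mathbb R^3)$ equal one on a ball centered at the origin that contains the $(T+1)$-neighborhood of the spatial support of $f_0$. By finite speed of propagation, $A$ may be replaced by $\chi A$ in the Dirac equation.

**Definition 2.2.** A finite family $(\Phi_j)$ of spinors is *admissible* if it is supported in a fixed ball and the map $c\mapsto\sum c_j\Phi_j$ has norm $\lesssim h^{3/2}$ from $\ell^2$ to $H^{M'}_h$.

For such a family, Sobolev's inequality, duality and Plancherel's theorem give respectively

$$
\sup_x\sum_j|\Phi_j(x)|^2\lesssim1,\qquad\sum_j|\langle\Phi_j,u\rangle|^2\lesssim h^3\|u\|_{L^2}^2,\qquad\sum_j\|P_K(\Phi_j^*u)\|_{L^2}^2\lesssim(hK)^3\|u\|_{L^2}^2.\tag{2.2}
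$$

The same bounds hold for $(h\nabla)^a\Phi_j$ with $|a|\le M'-2$.

The family $(\varphi_j)$ is admissible by Schur's test. Indeed, the entries of its Gram matrix in $H_h^{M'}$ are $O\big(h^6\langle(|q-q'|+|p-p'|)/\sqrt h\rangle^{-7}\big)$, so each row sums to $O(h^3)$.

### 2.4 Two-point functions

Let $x_\pm=x\pm hy/2$. For a kernel $\gamma$ with values in $4\times4$ matrices, such as $\psi\psi^*$, we define

$$
\mathcal W[\gamma](x,p)=(2\pi)^{-3}\int e^{-ip\cdot y}\operatorname{tr}\gamma(x_+,x_-)\,dy,
$$

$$
\Gamma_A[\gamma](x,y)=e^{-i\Theta_A}\gamma(x_+,x_-),\qquad\Theta_A=\int_{-1/2}^{1/2}y\cdot\mathbf A(x+shy)\,ds .
$$

The current of a matrix function $Y(x,y)$ is $J_\mu[Y]=\operatorname{tr}(\alpha_\mu Y|_{y=0})$. We also write $J[\gamma]=J[\Gamma_A[\gamma]]$, which does not depend on $A$. Finally,

$$
\|Y\|_{\mathcal Y_r}=\sum_{|a|+|b|\le12}\|\langle y\rangle^{-r}\nabla_y^a(h\nabla_x)^bY\|_{L^2(\mathbb R^6)} .
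$$

## 3. Main results

### 3.1 Main theorems

**Theorem 3.1.** *Let $(f,A^{\rm cl})$ be as in Section 2.3 and let $\varepsilon>0$. There are $h_0,c>0$ such that the following holds for $h<h_0$, with probability at least $1-e^{-c/\sqrt h}$.*

1. *The solution of (1.1) with data (2.1) exists and is smooth on $[0,T]$.*
2. *Its potential satisfies $\|\partial(A-A^{\rm cl})\|_{L^2([0,T]\times\mathbb R^3)}\le h^{1-\varepsilon}$. In particular, $(E,B)$ converges to $(E^{\rm cl},B^{\rm cl})$ at this rate.*
3. *Its Wigner transform satisfies*
$$\sup_{0\le t\le T}\big\|\mathcal W[\psi\psi^*](t,x,p)-f(t,x,p-\mathbf A^{\rm cl}(t,x))\big\|_{H^{-5}(\mathbb R^6)}\le h^{1-\varepsilon}.$$

**Theorem 3.2.** *Take $h=1/n$. Almost surely, the solutions $(\psi_n,A_n)$ exist on $[0,T]$ for all large $n$, and*

$$
A_n-A^{\rm cl}\to0\ \text{in }L^2_tL^6_x,\qquad\psi_n(t)\rightharpoonup0\ \text{in }L^2,\qquad J[\psi_n]\to J^{\rm cl}\ \text{in }\mathcal D'.
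$$

*Thus the limit $(0,A^{\rm cl})$ does not solve MD when $f\neq0$. The missing source is the Vlasov current of (1.2).*

**Remark 3.3.** The only restriction on $T$ is the existence of the classical solution. The recent preprint [Op] states global regularity for RVM with large data. For those data, the theorems then apply to every $T$. Our proof does not use [Op].

### 3.2 Steps of the proof

1. We construct an approximate solution for the *mean* state and prove its stability. We also invert $\Box$ on currents with a gain of two derivatives (Section 4).
2. We show that the phases are close to typical ones, simultaneously for a finite set of smooth potentials and for small perturbations of them (Section 5).
3. We write $\psi=\phi+w$, where $\phi$ has typical phases and is transported by the frequencies $K\le K_1$ of the true potential. The frequencies $K>K_1$ drive the error $w$ (Sections 6.1–6.3).
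4. We recover the bounds on the potential and close the bootstrap (Section 6.4).

## 4. First-order approximation

### 4.1 Evolution of two-point functions

For a potential $A$ with fields $(E,B)$, we set

$$
\mathcal LY=h^{-1}\Big(H\big(D_y+\tfrac h2D_x\big)Y-Y\,H\big(D_y-\tfrac h2D_x\big)\Big),\qquad
\mathcal M_AY=-m^0Y+(m^+\!\cdot\alpha)Y+Y(m^-\!\cdot\alpha),
$$

$$
m^0=\int_{-1/2}^{1/2}y\cdot E(x+shy)\,ds,\qquad m^\pm=\int_{-1/2}^{1/2}\big(\tfrac12\pm s\big)\,y\times B(x+shy)\,ds .
$$

All derivatives in $\mathcal L$ act on $Y$. Both operators are symmetric on $L^2(\mathbb R^6)$, and $\mathcal M_A$ is linear in $A$.

**Lemma 4.1.** *If $ih\partial_t\gamma=[H_A,\gamma]$, then $(i\partial_t-\mathcal L-\mathcal M_A)\Gamma_A[\gamma]=0$.*

*Proof.* We have $\nabla_{x_\pm}=\frac12\nabla_x\pm h^{-1}\nabla_y$ and $\mathbf A(x_\pm)=\int_{-1/2}^{1/2}\frac d{ds}\big[(s\pm\frac12)\mathbf A(x+shy)\big]ds$. Together with $y\times B=\nabla(y\cdot\mathbf A)-(y\cdot\nabla)\mathbf A$, this gives

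$$
\big(\mp ih\nabla_{x_\pm}-\mathbf A(x_\pm)\big)e^{i\Theta_A}=e^{i\Theta_A}\big(D_y\pm\tfrac h2D_x\pm hm^\pm\big)
$$

as operators. Moreover, $h\partial_t\Theta_A+A_0(x_+)-A_0(x_-)=-hm^0$. Inserting these identities in the equation for $\gamma$ gives the result. ∎

### 4.2 The mean state

**Proposition 4.2.** *There is a smooth, compactly supported matrix function $\mathsf f_1(t,x,p)$ such that*

$$
\Gamma^{\rm app}=\chi(hy)\int\big(\tfrac12f\,\Pi_+(p)+h\mathsf f_1\big)e^{ip\cdot y}dp
$$

*satisfies, uniformly on $[0,T]$,*

$$
\|(i\partial_t-\mathcal L-\mathcal M_{\chi A^{\rm cl}})\Gamma^{\rm app}\|_{\mathcal Y_0}+\|\Gamma_{\chi A^{\rm cl}(0)}[\gamma_0]-\Gamma^{\rm app}(0)\|_{\mathcal Y_0}\lesssim h .
$$

*Moreover, $J[\Gamma^{\rm app}]=J^{\rm cl}+hJ^1$, with $J^1$ smooth, compactly supported and independent of $h$.*

*Proof.* The cutoff $\chi(hy)$ produces errors $O(h^\infty)$. Replacing the fields at $x+shy$ by their values at $x$ produces errors $O(h)$. After this replacement, the operator acts on a symbol $\mathsf f(t,x,p)$ as

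$$
i\Big(\mathcal D_t\mathsf f+\tfrac12\sum_k\{\alpha_k,\mathcal D_k\mathsf f\}\Big)-h^{-1}[H(p),\mathsf f],
$$

where $\mathcal D_t=\partial_t+E^{\rm cl}\cdot\nabla_p$ and $\mathcal D_k=\partial_{x_k}+(B^{\rm cl}\times\nabla_p)_k$.

The commutator vanishes on $f\Pi_+$. Since $\{\alpha_k,\Pi_+\}=\alpha_k+v_k$ and $\sum_k\mathcal D_kv_k=0$, the first parenthesis applied to $f\Pi_+$ equals

$$
(\mathcal D_tf)\Pi_++f\,\mathcal D_t\Pi_++\tfrac12\sum_k(\alpha_k+v_k)\mathcal D_kf .
$$

We have $\Pi_\pm\alpha_k\Pi_\pm=\pm v_k\Pi_\pm$ and $\Pi_\pm(\mathcal D_t\Pi_+)\Pi_\pm=0$. Hence the two diagonal blocks of this matrix are $(\mathcal D_tf+v\cdot\mathcal Df)\Pi_+$ and $0$. The first vanishes by (1.2). The map $[H(p),\cdot]$ is invertible on the off-diagonal blocks, and this determines $\mathsf f_1$.

For the data, let $\mathsf F(q,y)=e^{iy\cdot\mathbf A^{\rm cl}(0,q)}\int\frac12f_0(q,p)\Pi_+(p)e^{ip\cdot y}dp$. The kernel $\gamma_0(x_+,x_-)$ vanishes unless $|y|\lesssim h^{-1/2}$. It is a Riemann sum of mesh $h$, for a function of $(q,p)$ varying at scale $\sqrt h$. Poisson summation therefore gives

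$$
\gamma_0(x_+,x_-)=\int\mathsf F(x+\sqrt h\,z,y)\,\zeta\big(z+\tfrac{\sqrt h}2y\big)\zeta\big(z-\tfrac{\sqrt h}2y\big)\,dz+O(h^\infty).
$$

The product of the two factors $\zeta$ is even in $z$, and its integral is $1+O(h|y|^2)$. So the right-hand side is $\mathsf F(x,y)+O(h)$ in $\mathcal Y_0$. It remains to note that $\Theta_{\chi A^{\rm cl}}=y\cdot\mathbf A^{\rm cl}(x)+O(h|y|^2)$ on the support. ∎

For a potential $W$ we write $\gamma_W(t)=U_W(t,0)\gamma_0U_W(0,t)$.

**Proposition 4.3.** *Assume that $\mathbf W(0)=\chi\mathbf A^{\rm cl}(0)$ and that $\partial W$ and $\nabla\partial W$ are bounded in $L^1_tW_h^{12,\infty}$. Then $Y_2=\Gamma_W[\gamma_W]-\Gamma^{\rm app}$ satisfies*

$$
\|Y_2(t)\|_{\mathcal Y_0}+\int_0^t\|(i\partial_t-\mathcal L-\mathcal M_W)Y_2\|_{\mathcal Y_0}\lesssim h+\int_0^t\|\partial(W-\chi A^{\rm cl})\|_{H^{12}_h}.
$$

*Proof.* By Lemma 4.1 and Proposition 4.2, the source is $\mathcal M_{W-\chi A^{\rm cl}}\Gamma^{\rm app}+O(h)$. It obeys the stated bound because $\Gamma^{\rm app}$ is smooth and rapidly decreasing in $y$.

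The derivatives $\nabla_y$ and $h\nabla_x$ commute with $\mathcal L$. On the support of $Y_2$ we have $|hy|\lesssim1$. Their commutators with $\mathcal M_W$ therefore have coefficients bounded in $L^1_tL^\infty$. The $L^2$ energy estimate and Gronwall's lemma conclude. ∎

### 4.3 Non-resonant interactions

**Proposition 4.4.** *For each $\mu$ there are Fourier multipliers $\mathcal T_\pm$, mapping functions of $(x,y)$ to functions of $x$, such that*

$$
\|P_K\mathcal T_\pm Y\|_{L^2}\lesssim K^{-1}\|P_KY\|_{\mathcal Y_4}\qquad(K\ge2)
$$

*and, whenever $(i\partial_t-\mathcal L)Y=\mathcal S$,*

$$
\int_s^te^{\pm i(t-r)|D|}J_\mu[Y](r)\,dr=i\mathcal T_\pm Y(t)-ie^{\pm i(t-s)|D|}\mathcal T_\pm Y(s)-\int_s^te^{\pm i(t-r)|D|}\mathcal T_\pm\mathcal S(r)\,dr.\tag{4.1}
$$

*In particular,*

$$
\|\Box_0^{-1}J[Y]\|_{K,2}\lesssim K^{-2}\big(\|Y\|_{L^2_t\mathcal Y_4}+\|Y(0)\|_{\mathcal Y_4}+\|\mathcal S\|_{L^1_t\mathcal Y_4}\big).\tag{4.2}
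$$

*Proof.* Let $(k,p)$ be dual to $(x,y)$. Set $p_\pm=p\pm hk/2$ and $\Lambda=(1+|p|^2+|hk|^2)^{1/2}$. On the block $\Pi_\iota(p_+)\,Y\,\Pi_{\iota'}(p_-)$, the operator $\mathcal L$ is multiplication by $\omega=(\iota\langle p_+\rangle-\iota'\langle p_-\rangle)/h$.

- If $\iota=\iota'$, then $|k|-|\omega|\gtrsim|k|\Lambda^{-2}$, because $1-|v|\gtrsim\langle p\rangle^{-2}$. The $p$-derivatives of $\omega$ are $O(|k|)$.
- If $\iota\ne\iota'$, then $|\omega|-|k|\gtrsim(h\Lambda)^{-1}$, because $\langle p\rangle-|p|\gtrsim\langle p\rangle^{-1}$. The $p$-derivatives of $\omega$ are $O(1/h)$.

Since $h|k|\le\Lambda$, both cases give

$$
|\nabla_p^n(\mathcal L\pm|k|)^{-1}|\lesssim|k|^{-1}\Lambda^{2n+2}.
$$

Hence $\Lambda^{-12}(\mathcal L\pm|k|)^{-1}$ is $O(|k|^{-1})$ in $H^4_p$. Define $\mathcal T_\pm Y=J_\mu[(\mathcal L\pm|D_x|)^{-1}Y]$. The trace at $y=0$ is an integral in $p$, so the bound on $\mathcal T_\pm$ follows from the duality between $H^4_p$ and $H_p^{-4}$.

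To obtain (4.1), integrate in $r$ the identity

$$
i\partial_r\big(e^{\pm i(t-r)|k|}Y\big)=e^{\pm i(t-r)|k|}\big((\mathcal L\pm|k|)Y+\mathcal S\big).
$$

Duhamel's formula then gives (4.2). ∎

## 5. Initial data for exact solutions

### 5.1 A finite set of potentials

Fix $\tilde\chi\in C_c^\infty$ equal to one on the support of $\chi$, and a cube containing the support of $\tilde\chi$. We consider real trigonometric polynomials in $(t,x)$, of period $2T$ in $t$ and periodic on that cube, such that:

- their frequencies have size at most $K_0^4$;
- their coefficients are multiples of $h^2$, with $\ell^2$ norm at most $h^{3/4}$.

Let $\mathcal N$ be the set of potentials $b$ whose components are $\tilde\chi$ times such a polynomial. Then

$$
\log\#\mathcal N\lesssim K_0^{16}\log(1/h)\le h^{-1/4},\qquad\|\partial^nb\|_{L^\infty}\lesssim h^{3/4}K_0^{8+4n}.
$$

We set $W_b=\chi A^{\rm cl}+b$ and $U_b=U_{W_b}$. The potentials $W_b$ are uniformly bounded in $C^N$, and the propagators $U_b$ are uniformly bounded on each $H^n_h$.

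**Definition 5.1.** A real potential $V$ is *small* if

$$
\|V\|_*:=\|\langle D\rangle^{3/2}\langle hD\rangle^{M'+1}V\|_{L^2_{t,x}}\le h^{1+\sigma/2}.
$$

By the Cauchy–Schwarz inequality, a small potential satisfies $\|V\|_{L^1_tW_h^{M,\infty}}\le h^{1+\sigma/3}$.

### 5.2 Typical phases

Given $b$, $V$ and $g$, we set $W=W_b+V$, $\phi=U_W(t,0)\Phi g$, and

$$
J^{\rm int}=J[\phi]-J[\gamma_W],\qquad Z^{\rm int}=\Box_0^{-1}J^{\rm int}+\big(\cos(t|D|)|D|^{-2}J^{\rm int}_0(0),\,0\big).
$$

**Proposition 5.2.** *For each $b\in\mathcal N$ there is a set $\mathcal G_b$ of phases, of probability at least $1/2$, such that the following hold for all $g\in\mathcal G_b$ and all small $V$.*

*(a) $\|\phi\|_{L^\infty_tW_h^{M'-4,\infty}}\lessapprox1$.*

*(b) $\|P_{\le K_0}J^{\rm int}\|_{L^2_{t,x}}+\|P_{\le K_0}J_0^{\rm int}(0)\|_{\dot H^{-1}}\le h$.*

*(c) For $K>K_0$: $\ \|Z^{\rm int}\|_{K,2}+\|Z^{\rm int}\|_{K,4}\lessapprox h^{3/2}K^{-1/2}\langle hK\rangle^{-M-1}$.*

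*(d) For $K_1<K\le1/h$, $|a|\le M$ and $u\in L^2$:*
$$\big\|\mathrm{Av}_KP_K\big(((h\nabla)^a\phi)^*\alpha_\mu U_b(t,0)u\big)\big\|_{L^2_{t,x}}\lessapprox h^{-2\sigma}(hK)^{1/2}\|u\|_{L^2}.$$

*(e) $\sup_t\|\mathcal W[\phi\phi^*]-\mathcal W[\gamma_W]\|_{H^{-5}}\le h$.*

*Proof.* **Step 1: estimates in mean square for $V=0$.** Let $\Phi^1,\Phi^2$ be any two admissible families, and let $s\in[0,T]$. Set

$$
\Phi^i(t)=U_b(t,0)\Phi^i,\qquad\phi^i=\Phi^i(t)g,\qquad\tilde\gamma=\phi^1\phi^{2*}-\mathbb E\,\phi^1\phi^{2*}.
$$

We prove the analogues of (a)–(e) for these objects, restricted to $t\ge s$. The probabilistic inequalities used are stated in Section 8.4.

*(a).* By (2.2) and (8.3), all moments of $(h\partial)^a\phi^1(t,x)$ are bounded for $|a|\le M'-3$. The support is bounded, so the Sobolev embedding $W^{1,q}_{t,x}\subset L^\infty$ with $q$ large gives (a).

*(b).* By (2.2) and (8.3), for fixed $t$, $y$ and any test function $G$,

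$$
\mathbb E\Big|\int G(x)\tilde\gamma(x_+,x_-)\,dx\Big|^2\lesssim h^3\int|G(x)|^2\sum_j|\Phi_j^1(t,x_+)|^2dx\lesssim h^3\|G\|_{L^2}^2.\tag{5.1}
$$

We may restrict $G$ to the bounded support of $\tilde\gamma$. Each Fourier coefficient of $J[\tilde\gamma]$ then has variance $O(h^3)$. The two norms in (b) are thus $O((hK_0)^{3/2})$ in mean square.

*(c).* Let $Y=\Gamma_{W_b}[\tilde\gamma]$. It satisfies $(i\partial_t-\mathcal L)Y=\mathcal M_{W_b}Y$, and $|hy|\lesssim1$ on its support.

Let $Y'$ denote either $Y$ or $\mathcal M_{W_b}Y$. Each derivative of $Y'$ with respect to $\nabla_y$ and $h\nabla_x$ is a sum of centered products of derivatives of $\phi^1$ and $\phi^2$, with coefficients $O(\langle y\rangle)$. So (5.1) and (2.2) give, for any linear form $\mathfrak l$ on $\mathcal Y_4$,

$$
\mathbb E|\mathfrak l(Y')|^2\lesssim h^3\|\mathfrak l\|^2,\qquad\mathbb E\|P_KY'\|_{\mathcal Y_4}^2\lesssim(hK)^3 .
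$$

We apply (4.1) to $F=P_K\Box_s^{-1}J[Y]$ and to $K^{-1}\partial_tF$. By Bernstein's inequality, evaluating $|D|^{-1}e^{\pm it|D|}P_K\mathcal T_\pm$ at a point is a linear form of norm $O(K^{-1/2})$. Hence

$$
\mathbb E\|F(t)\|_{L^2}^2+\sup_x\mathbb E|F(t,x)|^2\lesssim h^3K^{-1}.
$$

By (8.3), $\mathbb E\|F(t)\|^4_{L^4}\lesssim\int(\mathbb E|F|^2)^2dx\lesssim(h^3K^{-1})^2$. The free wave in $Z^{\rm int}$ is estimated in the same way, directly from (5.1). Applying $M+2$ further derivatives $h\nabla_x$ gives the additional factor $\langle hK\rangle^{-M-2}$.

*(d).* The operator to be bounded is $\sum_j\bar g_j\mathsf A_j$, where

$$
\mathsf A_ju=\mathrm{Av}_KP_K\big(1_{t\ge s}((h\nabla)^a\Phi_j^1(t))^*\alpha_\mu U_b(t,0)u\big).
$$

By (2.2) and Plancherel's theorem,

$$
\Big\|\sum\mathsf A_j^*\mathsf A_j\Big\|\lesssim(hK)^3,\qquad\sum\|\mathsf A_j\|_{HS}^2\lesssim K^3 .
$$

The norm $\|\sum\mathsf A_j\mathsf A_j^*\|^{1/2}$ is that of the map $(u_j)\mapsto\sum\mathsf A_ju_j$. By Lemma 8.3 it is

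$$
\lessapprox K^{-1/2}+(hK)^{1/2}\lesssim h^{-2\sigma}(hK)^{1/2}.
$$

We conclude with (8.4) for large $q$, interpolating the Schatten norm between the operator norm and the Hilbert–Schmidt norm.

*(e).* The Fourier transform of $\mathcal W[\tilde\gamma]$ at $\xi\in\mathbb R^6$ is the centered version of $\langle\phi^2,T_\xi\phi^1\rangle$, where $T_\xi$ is a unitary phase-space translation. Since $\|h^{-1}[H_{W_b},T_\xi]\|\lesssim|\xi|$, this quantity and its time derivative have variance $O(h^3\langle\xi\rangle^2)$. Integrating in $t$ and then in $\xi$ shows that the norm in (e) is $O(h^{3/2})$ in mean square.

**Step 2: all small $V$ at once.** We use Dyson's series

$$
U_W(t,0)=U_b(t,0)\sum_{n\ge0}(ih)^{-n}\int_{0<s_1<\dots<s_n<t}\tilde V(s_n)\cdots\tilde V(s_1)\,ds,
$$

where $\tilde V(s)=U_b(0,s)\,\alpha[V(s)]\,U_b(s,0)$.

Let $\nu$ be the probability measure on the triples $(s,k,\mu)$ whose density is proportional to $\langle k\rangle^{-3}\langle hk\rangle^{-2}$. By Fourier inversion, $\alpha[V(s)]\,ds$ is a superposition, with respect to $\nu$, of the multiplication operators $\langle hk\rangle^{-M'}e^{ik\cdot x}\alpha_\mu$. These operators are uniformly bounded on $H_h^{M'}$. The coefficient $\mathsf v$ of the superposition satisfies

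$$
\|\mathsf v\|_{L^2(\nu)}\lesssim\sqrt{\log(1/h)}\,\|V\|_*\le h^{1+\sigma/3}.
$$

Let $\mathsf P=\sum_n2^{-n-1}\nu^{\otimes n}$. To a time-ordered sequence $\omega$ of $n$ triples we associate its last time $s_\omega$, with $s_\omega=0$ if $n=0$. We also associate the product $O_\omega$ of the corresponding operators, each conjugated by $U_b$, divided by $C_1^n$. For $C_1$ large, the families $O_\omega\Phi$ are uniformly admissible. They do not depend on $V$. The series becomes

$$
U_W(t,0)\Phi=\int c(\omega)\,1_{t\ge s_\omega}U_b(t,0)O_\omega\Phi\,d\mathsf P(\omega),\qquad
\|c\|_{L^2(\mathsf P)}^2\le\sum_n2^{n+1}(C_1h^{\sigma/3})^{2n}\lesssim1 .
$$

Only $c$ depends on $V$. Each quantity in (a)–(e) is the norm of a linear or bilinear superposition of the objects of Step 1. By the Cauchy–Schwarz inequality, it is bounded by the $L^2(\mathsf P)$ or $L^2(\mathsf P\otimes\mathsf P)$ norm of the corresponding quantity of Step 1.

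These last norms do not depend on $V$, and Step 1 bounds their mean squares. Markov's inequality defines $\mathcal G_b$. The union over $K$ costs a logarithm, thanks to the spare factor $\langle hK\rangle^{-1}$ in (c). ∎

**Proposition 5.3.** *With probability at least $1-e^{-c/\sqrt h}$, for every $b\in\mathcal N$ there is $g^b\in\mathcal G_b$ such that*

$$
\|\Phi(g-g^b)\|_{H_h^{M'}}\lesssim h^{5/4}.\tag{5.2}
$$

*Proof.* Apply (8.5) with $r=h^{-1/4}$ to each $\mathcal G_b$, and use $\log\#\mathcal N\le h^{-1/4}$. Then use the admissibility of $\Phi$. ∎

From now on, $g$ is fixed in this event.

Let $b\in\mathcal N$ and $w(0)=\Phi(g-g^b)$. By (5.2) and Sobolev's inequality, $\|w(0)\|_{W^{M,\infty}_h}\lesssim h^{-1/4}$. Let $J^{\rm int}(0)$ be computed from $g^b$. Propositions 4.2 and 5.2(a) then give

$$
\big\||\psi(0)|^2-J_0^{\rm cl}(0)-J_0^{\rm int}(0)\big\|_{L^2}\lessapprox h,\qquad\big\||\psi(0)|^2\big\|_{H^M_h}\lessapprox1.\tag{5.3}
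$$

These functions have bounded support. Adding Proposition 5.2(b), we get

$$
\|P_{\le K_0}\partial Z(0)\|_{L^2}\lessapprox h.\tag{5.4}
$$

## 6. Exact multiphase high-frequency solutions

### 6.1 Assumptions

The unknowns $(\psi,Z)$ solve the Dirac equation with potential $\chi(A^{\rm cl}+Z)$, coupled to $\Box Z=J[\psi]-J^{\rm cl}$. Standard energy estimates give a local solution with $\psi,\partial Z\in C_tH^\infty$. It continues as long as $\|\psi\|_{H^2}$ stays bounded.

**Assumptions 6.1.** The solution exists on $[0,t_*]\subset[0,T]$, and on this interval

$$
\|P_{\le K_0}\partial Z\|_{L^\infty_tL^2}\le h^{1-4\sigma},\tag{A1}
$$
$$
\|Z\|_{K,2}\le e_K:=h^{3/2-\sigma}K^{-1/2}\langle hK\rangle^{-M-1}+h^{1-\theta}K^{-2}\qquad(K>K_0),\tag{A2}
$$
$$
\|Z\|_{K,\infty}\le h^{11/10}\langle hK\rangle^{-14}\qquad(K>K_1),\tag{A3}
$$
$$
\|P_{>K_2}\partial Z\|_{L^2_tH^M_h}\le h^{1-\theta/2}.\tag{A4}
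$$

### 6.2 Decomposition of the solution

We write $\chi A=W+R$, with

$$
W=\chi(A^{\rm cl}+P_{\le K_1}Z),\qquad R=\chi P_{>K_1}Z .
$$

Bernstein's inequality and dyadic summation give the following bounds:

$$
\|\partial W\|_{L^2_tW^{12,\infty}_h}+\|\nabla\partial W\|_{L^2_tW^{12,\infty}_h}\lesssim1,\tag{6.1}
$$
$$
\int_0^t\|\partial(W-\chi A^{\rm cl})\|_{H^{12}_h}\lesssim h+\int_0^t\|P_{\le K_0}\partial Z\|_{L^2},\tag{6.2}
$$
$$
\|(R,\partial R)\|_{L^2_tH_h^{12}}\lesssim h^{1-\sigma},\qquad\|\partial R\|_{L^2_tW_h^{12,\infty}}\lesssim1,\qquad\|\mathbf R\|_{L^\infty_tW_h^{12,\infty}}\lesssim h^{1/2}.\tag{6.3}
$$

For (6.1) we use $\sum_{K_0<K\le K_1}K^{7/2}e_K\lesssim h^{5\sigma}$, and for (6.2) we use $\sum_{K_0<K\le K_1}Ke_K\lesssim h$. At low frequencies we use $\dot H^1\subset L^6$. The last bound in (6.3) follows from (A3) and from $\|P_K\mathbf Z\|_{L^\infty_{t,x}}\lesssim K^{1/2}\|Z\|_{K,\infty}$, which holds because $\mathbf Z(0)=0$.

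**Lemma 6.2.** *There is $b\in\mathcal N$ such that $V=1_{[0,t_*]}(W-W_b)$ is small.*

*Proof.* Extend $G=\chi P_{\le K_0}Z$ by a constant for $t>t_*$, and then evenly and $2T$-periodically. By (A1), $\|\partial G\|_{L^2_tH^2}\lesssim K_0^2h^{1-4\sigma}$.

We truncate the Fourier series of $G$ at frequency $K_0^4$, round its coefficients and multiply by $\tilde\chi$. This gives $b\in\mathcal N$ with $\|G-b\|_{L^2_tH^2}\lesssim h^{1+\kappa}$. Each further derivative of $G$ or $b$ costs at most $K_0^4\ll1/h$, so $\|G-b\|_*\lesssim h^{1+\kappa}$.

By (A2), the rest of $V$ has norm

$$
\lesssim\sum_{K_0<K\le K_1}K^{3/2}e_K\lesssim h^{3/2-\sigma}K_1+h^{1-\theta}K_0^{-1/2}\lesssim h^{1+\sigma}.\qquad∎
$$

With this $b$, we define

$$
\phi=U_W(t,0)\Phi g^b,\qquad w=\psi-\phi .
$$

Proposition 5.2 applies to $\phi$. It holds for all small $V$, so it does not matter that $V$ depends on $g$. The error solves

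$$
(ih\partial_t-H_{W_b})w=\alpha[V+R]\,w+\alpha[R]\,\phi,\qquad\|w(0)\|_{H^M_h}\lesssim h^{5/4}.\tag{6.4}
$$

### 6.3 Estimates for $w$

We measure $w$ in the norm

$$
\|w\|_X=\sum_{|a|\le M}\big\|U_b(0,t)(h\nabla)^aw(t)\big\|_{V^2([0,t_*];L^2)}.
$$

Here $\|u\|_{V^2}$ is $\sup_t\|u(t)\|_{L^2}$ plus the supremum, over partitions, of $(\sum_i\|u(t_i)-u(t_{i-1})\|_{L^2}^2)^{1/2}$. This norm is finite because $w$ is smooth. By Lemma 8.2,

$$
\|w\|_{L^\infty_tH^M_h}+h^{1+\delta}\|w\|_{L^2_tW_h^{12,\infty}}\lesssim\|w\|_X.\tag{6.5}
$$

**Proposition 6.3.** $\|w\|_X\lessapprox h^{1-3\sigma}$.

*Proof.* We apply $(h\nabla)^a$ to (6.4). The commutator with $W_b$ is $O(h\|w\|_{H_h^{|a|-1}})$ in $L^2$, and is handled by induction on $|a|$. A source $F$ contributes at most $Ch^{-1}\|F\|_{L^1_tH^M_h}$ to $\|w\|_X$.

*Terms containing $w$.* Write $R=R'+R''$ with $R''=\chi P_{>K_2}Z$. By the smallness of $V$ and (A3),

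$$
h^{-1}\|\alpha[V+R']w\|_{L^1_tH_h^M}\lesssim\big(h^{\sigma/3}+h^{1/10-M\theta}\log(1/h)\big)\|w\|_X .
$$

Assumption (A4) gives $\|R''\|_{L^2_tH^M_h}\lesssim h^{2+\theta/2}$. The tame product estimate, (A3) and (6.5) then yield

$$
\begin{aligned}
h^{-1}\|\alpha[R'']w\|_{L^1_tH^M_h}&\lesssim h^{-1}\|R''\|_{L^1_tL^\infty}\|w\|_{L^\infty_tH^M_h}+h^{-1}\|R''\|_{L^2_tH^M_h}\|w\|_{L^2_tL^\infty}\\
&\lesssim(h^{1/10}+h^{\theta/2-\delta})\|w\|_X .
\end{aligned}
$$

All these terms are absorbed by the left-hand side.

*The frequencies $K>1/h$ of $\alpha[R]\phi$.* By Proposition 5.2(a), (A2) and (A4), they contribute

$$
\lessapprox h^{-1}\Big(\sum_{1/h<K\le K_2}\langle hK\rangle^Me_K+h^{2+\theta/2}\Big)\lesssim h^{1-\sigma}.
$$

*The frequencies $K_1<K\le1/h$.* We claim that, for every interval $I$, every function $G$ and $|a|\le M$,

$$
\begin{aligned}
&\Big\|\int_IU_b(0,s)\,(P_KG)\,\alpha_\mu(h\nabla)^a\phi\,ds\Big\|_{L^2}\\
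&\qquad\lessapprox h^{-2\sigma}(hK)^{1/2}\big(\|G\|_{L^2(I\times\mathbb R^3)}+K^{-1}\|\partial_tG\|_{L^2(I\times\mathbb R^3)}\big).
\end{aligned}\tag{6.6}
$$

On the intervals of the $\ell_K$-grid that are contained in $I$, we split $G=\mathrm{Av}_KG+(1-\mathrm{Av}_K)G$. The first part is bounded by the dual form of Proposition 5.2(d). The second part is bounded by Proposition 5.2(a) and Poincaré's inequality, since $\ell_K=K^{-1}(hK)^{1/2}$.

At most two pieces of $I$ remain, each of length at most $\ell_K$. They contribute $\lessapprox\ell_K^{1/2}\|G\|_{L^2(I\times\mathbb R^3)}$, and $\ell_K^{1/2}\le(hK)^{1/2}$ because $K\ge h^{-1/3}$. This proves (6.6).

The right-hand side of (6.6) is square-summable over any partition. We take for $G$ the derivatives $(h\nabla)^{a'}(P_{K/2}+P_K+P_{2K})Z_\mu$ and use Leibniz's rule. These frequencies therefore contribute

$$
\lessapprox h^{-1-2\sigma}\sum_{K_1<K\le1/h}(hK)^{1/2}e_K\lesssim h^{1-3\sigma}\log(1/h)+h^{1/2-\theta-2\sigma}K_1^{-3/2}\lessapprox h^{1-3\sigma}.\qquad∎
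$$

### 6.4 Estimates for $Z$ and bootstrap

**Proposition 6.4.** *Assumptions 6.1 imply the same inequalities with their right-hand sides divided by two.*

*Proof.* Let $Y_2$ be as in Proposition 4.3, which applies by (6.1). Set

$$
\tilde Y_1=\Gamma_{\chi A}[\psi\psi^*]-\Gamma_W[\phi\phi^*],\qquad Y_1=\chi(\sqrt h\,y)\,\tilde Y_1 .
$$

Then

$$
\Box Z=J^{\rm int}+J[Y_1]+J[Y_2]+hJ^1,\qquad J[Y_1]=J[\psi]-J[\phi].\tag{6.7}
$$

*Improvement of (A1).* By Propositions 5.2(a) and 6.3, and Bernstein's inequality,

$$
\|P_{\le K_0}J[Y_1]\|_{L^\infty_tL^2}\lessapprox h^{1-3\sigma}+K_0^{3/2}h^{2-6\sigma}\lesssim h^{1-3\sigma}.
$$

The trace theorem gives $\|J[Y_2]\|_{L^2}\lesssim\|Y_2\|_{\mathcal Y_0}$.

Let $d(t)=\|P_{\le K_0}\partial Z(t)\|_{L^2}$. The energy inequality, (5.4), Propositions 5.2(b) and 4.3, and (6.2) give

$$
d(t)\le Ch^{1-3\sigma-C\delta}+C\int_0^td(s)\,ds .
$$

The constant in front of the integral does not depend on $h$. Gronwall's lemma therefore improves (A1).

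*Improvement of (A2).* On the region $|y|\lesssim h^{-1/2}$, the derivatives $\nabla_y^a(h\nabla_x)^b$ of orders 1 to 12 of $\Theta_W$ and $\Theta_{\chi A}$ are bounded. This follows from (6.1) and the last bound of (6.3). We write

$$
\tilde Y_1=e^{-i\Theta_{\chi A}}(w\phi^*+\phi w^*+ww^*)+(e^{-i\Theta_{\chi A}}-e^{-i\Theta_W})\phi\phi^*,
$$

where the kernels are evaluated at $(x_+,x_-)$. For each $y$ in this region, the derivatives of order at most 12 of $\tilde Y_1$ are bounded in $L^2_{t,x}$ by a constant times

$$
\begin{aligned}
&\big(\|\phi\|_{L^\infty_tW_h^{12,\infty}}+\|w\|_{L^2_tW_h^{12,\infty}}\big)\|w\|_{L^\infty_tH_h^{12}}+\langle y\rangle\|R\|_{L^2_tH^{12}_h}\|\phi\|^2_{L^\infty_tW_h^{12,\infty}}\\
&\qquad\lessapprox\langle y\rangle h^{1-6\sigma}.
\end{aligned}
$$

At $t=0$ the second term is absent, and (5.2) gives $\|Y_1(0)\|_{\mathcal Y_4}\lessapprox h$. By Lemma 4.1,

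$$
(i\partial_t-\mathcal L)Y_1=\mathcal M_{\chi A}Y_1+\chi(\sqrt hy)\,\mathcal M_R\Gamma_W[\phi\phi^*]-[\mathcal L,\chi(\sqrt hy)]\tilde Y_1 .
$$

We estimate the three terms on the right.

- The coefficients of $\mathcal M_{\chi A}$ are $O(\langle y\rangle)$ in $L^2_tW_h^{12,\infty}$, by (6.1) and (6.3).
- The second term is $\lessapprox\langle y\rangle h^{1-\sigma}$ in $L^2_{t,x}$, together with its derivatives, by (6.3).
- The commutator has coefficients $O(h^{-1/2})$ and is supported where $|y|\sim h^{-1/2}$. They are therefore also $O(\langle y\rangle)$.

Since $\langle y\rangle^{-2}\in L^2(\mathbb R^3)$, we obtain

$$
\|Y_1\|_{L^2_t\mathcal Y_4}+\|(i\partial_t-\mathcal L)Y_1\|_{L^1_t\mathcal Y_4}\lessapprox h^{1-6\sigma}.
$$

By Proposition 4.3, (6.1), (6.2) and (A1), $Y_2$ satisfies the same bounds. We now apply (4.2) to $Y_1$ and $Y_2$, and use (5.3) for the initial data. This gives

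$$
\|Z-Z^{\rm int}\|_{K,2}\lessapprox h^{1-6\sigma}K^{-2}\qquad(K>K_0).\tag{6.8}
$$

Together with Proposition 5.2(c), this improves (A2).

*Improvement of (A4).* The tame product estimate and (6.5) give $\|J[\psi]-J[\phi]\|_{L^1_tH^M_h}\lessapprox h^{1-6\sigma}$.

By Proposition 5.2(a), $J[\phi]$ has more than $M+1/\theta$ controlled derivatives. Hence $\|P_{>K_2}(J[\phi]-J^{\rm cl})\|_{H^M_h}\lessapprox h$. By (5.3), the initial data contribute $\lessapprox K_2^{-1}$. The energy inequality gives

$$
\|P_{>K_2}\partial Z\|_{L^\infty_tH_h^M}\lessapprox h^{1-6\sigma},
$$

which improves (A4).

*Improvement of (A3).* For $K>K_1$, Bernstein's inequality, (6.8) and the $L^4$ bound of Proposition 5.2(c) give

$$
\|Z\|_{K,\infty}\lessapprox h^{1-6\sigma}K^{-1/2}+h^{3/2}K^{1/4}\langle hK\rangle^{-1}\lesssim h^{5/4-7\sigma}.
$$

This suffices when $hK\le h^{-1/100}$, because $5/4-7\sigma-14/100>11/10$. For larger $K$, (A4) and Bernstein's inequality give

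$$
\|Z\|_{K,\infty}\lesssim h^{1/2-\theta}\langle hK\rangle^{1/2-M},
$$

which suffices because $M\ge80$. ∎

## 7. Putting everything together

*Proof of Theorem 3.1.* We take $\sigma<\varepsilon/5$ and work on the event of Proposition 5.3.

Assumptions 6.1 hold for small $t_*$, by (5.4) and the smoothness of the local solution. The quantities they involve are continuous in $t_*$, and Proposition 6.4 improves them. Propositions 5.2(a) and 6.3 also bound $\|\psi\|_{H^M_h}$ uniformly in $t_*$. Hence $t_*=T$, which proves point 1.

Summing (A1) and (A2) gives

$$
\|\partial Z\|_{L^2_{t,x}}\lesssim h^{1-4\sigma}+\sum_{K>K_0}Ke_K\lesssim h^{1-4\sigma},
$$

which proves point 2.

For point 3, the Fourier transform of $\mathcal W[\psi\psi^*]-\mathcal W[\phi\phi^*]$ is bounded by $C(\|\psi\|_{L^2}+\|\phi\|_{L^2})\|w\|_{L^2}\lessapprox h^{1-3\sigma}$. The difference $\mathcal W[\phi\phi^*]-\mathcal W[\gamma_W]$ is controlled by Proposition 5.2(e). Finally,

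$$
\operatorname{tr}\gamma_W(x_+,x_-)=e^{i\Theta_W}\operatorname{tr}(\Gamma^{\rm app}+Y_2),\qquad\|Y_2\|_{L^\infty_tL^2}\lesssim h^{1-4\sigma}.
$$

By (6.2) and $\mathbf Z(0)=0$, we have $\|\mathbf W-\chi\mathbf A^{\rm cl}\|_{L^\infty_tL^2}\lesssim h^{1-4\sigma}$. Hence

$$
\operatorname{tr}\gamma_W(x_+,x_-)=e^{iy\cdot\mathbf A^{\rm cl}(x)}\int f(t,x,p)e^{ip\cdot y}dp+O_{L^2}(h^{1-4\sigma}).
$$

Taking the Fourier transform in $y$ proves point 3. ∎

*Proof of Theorem 3.2.* The probabilities $e^{-c\sqrt n}$ are summable, so the Borel–Cantelli lemma applies. Point 2 of Theorem 3.1 gives the convergence of $A_n$. It also shows that $J[\psi_n]-J^{\rm cl}=\Box Z$ tends to zero in $\mathcal D'$.

If $u$ is a weak limit point of $\psi_n(t)$, the Wigner measure of that subsequence dominates $|u|^2dx\otimes\delta_{p=0}$ [LP]. By point 3, this measure is absolutely continuous. Hence $u=0$. ∎

## 8. Appendix

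All estimates below are uniform in $b\in\mathcal N$. We extend $A^{\rm cl}$ smoothly to a neighborhood of $[0,T]$.

### 8.1 WKB representation

The following construction is classical; see [Ya]. Let $S_\pm(t,x,p)$ solve

$$
\partial_tS_\pm\pm\langle\pi_\pm\rangle+W_{b,0}=0,\qquad\pi_\pm=\nabla_xS_\pm-\mathbf W_b,\qquad S_\pm|_{t=s}=x\cdot p .
$$

By the method of characteristics, the solution exists for $|t-s|\le\tau_0$. It has the form

$$
S_\pm=x\cdot p\mp(t-s)\langle p\rangle+(t-s)\varsigma_\pm,
$$

where $\varsigma_\pm$ and its derivatives are bounded uniformly in $p$. Here and below, derivatives are taken up to a fixed order. Let $\hat u$ denote the unitary semiclassical Fourier transform.

**Lemma 8.1.** *There are matrix amplitudes $a_\pm$, bounded with their derivatives, such that*

$$
U_b(t,s)u=\sum_\pm(2\pi h)^{-3/2}\int e^{iS_\pm/h}a_\pm(t,x,p)\,\hat u(p)\,dp+\mathcal R(t,s)u\tag{8.1}
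$$

*for $|t-s|\le\tau_0$, where $\mathcal R$ has norm $O(h)$ on $H^n_h$ for $n\le M+2$.*

*Proof.* We have

$$
(ih\partial_t-H_{W_b})(e^{iS_\pm/h}a)=e^{iS_\pm/h}\big[(\pm\langle\pi_\pm\rangle-H(\pi_\pm))a+ih(\partial_t+\alpha\cdot\nabla)a\big].
$$

Choose $a_\pm$ in the range of $\Pi_\pm(\pi_\pm)$, equal to this projector at $t=s$, and such that $\Pi_\pm(\partial_t+\alpha\cdot\nabla)a_\pm=0$. This is a linear ordinary differential equation along the rays, with bounded coefficients.

Adding the corrector $\mp\frac{ih}{2\langle\pi_\pm\rangle}(\partial_t+\alpha\cdot\nabla)a_\pm$ leaves an error $O(h^2)$ in the equation. Since $\nabla_x\nabla_pS_\pm$ is close to the identity, these oscillatory integral operators are uniformly bounded on $L^2$ [AF]. Differentiating them shows that they are also bounded on $H^n_h$. Duhamel's formula concludes. ∎

### 8.2 Strichartz estimates

**Lemma 8.2.** *There is an absolute integer $n_0$ such that, for dyadic $\Lambda\geq1$,*

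$$
\|P_{\le\Lambda/h}U_b(t,0)u\|_{L^2_tL^\infty}\lesssim\Lambda^{n_0}h^{-1}\|u\|_{L^2}.\tag{8.2}
$$

*Moreover, (6.5) holds.*

*Proof.* Let $|t-s|\le c\Lambda^{-3}$ and $|p|\lesssim\Lambda$. Then

$$
\nabla_p^2S_\pm=\mp(t-s)\,\nabla^2\langle\cdot\rangle\big(p-\mathbf W_b(s,x)\big)+O(|t-s|^2).
$$

This matrix is definite, with eigenvalues of size $\gtrsim|t-s|\Lambda^{-3}$. The higher $p$-derivatives of $S_\pm$ are $O(|t-s|)$.

We use stationary phase for the main terms of (8.1) and Bernstein's inequality for $\mathcal R$. This gives

$$
\|P_{\le\Lambda/h}U_b(t,s)P_{\le\Lambda/h}\|_{L^1\to L^\infty}\lesssim\Lambda^C\big(h^{-3}\langle(t-s)/h\rangle^{-3/2}+h^{-2}\big).
$$

The integral of the right-hand side in $t$ is $O(\Lambda^Ch^{-2})$. The $TT^*$ argument on $O(\Lambda^3)$ time intervals proves (8.2).

Interpolating with Bernstein's inequality, we get (8.2) in $L^q_tL^\infty$ for $q=2+\delta$, with $h^{-1-\delta}$ in place of $h^{-1}$. For $q>2$, the space $V^2$ embeds in the atomic space $U^q$ [HHK]. So this estimate extends from $U_b(t,0)u$ to $U_b(t,0)u(t)$, with $\|u\|_{V^2}$ on the right. We apply it to the derivatives of $w$ and sum over $\Lambda$, using $M\ge n_0+13$. ∎

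### 8.3 Velocity averaging

**Lemma 8.3.** *Let $(\Phi_j)$ be admissible, $\sum_j\|u_j\|_{L^2}^2\le1$ and $|a|\le M$. For an interval $I\subset[0,T]$, set*

$$
F=1_I(t)\sum_j\big((h\nabla)^aU_b(t,0)\Phi_j\big)^*\alpha_\mu U_b(t,0)u_j .
$$

*Then, for $2\le K\le1/h$,*

$$
\|\mathrm{Av}_KP_KF\|_{L^2_{t,x}}\lessapprox K^{-1/2}+(hK)^{1/2}.
$$

*Proof.* Let $\Lambda=h^{-\delta}$. We may assume that $I$ has length at most $\tau=c\Lambda^{-3}$. Let $s$ be its left endpoint.

We insert (8.1) in both factors and restrict the momentum $p'$ of the first factor to $|p'|\le\Lambda$. By admissibility and (2.2), the total error is $\lessapprox h$ in $L^\infty_tL^2$. Writing the momentum of the second factor as $p=p'+hk$, we are left with finitely many terms

$$
F=\iint e^{i\Psi}\,\mathsf a\,C(k,p')\,dk\,dp',\qquad\Psi=h^{-1}\big(S_\iota(t,x,p'+hk)-S_{\iota'}(t,x,p')\big).
$$

The amplitude $\mathsf a$ may be cut off to a bounded set in $(t,x)$, and its $(t,x)$-derivatives are $\lessapprox1$.

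The coefficient $C$ is a component of $\sum_j\overline{\hat\Phi_j(p')}\,\hat u_j(p)$, computed at time $s$. Its norm in $L^2(dp\,dp')$ is $O(h^{3/2})$ by admissibility. Hence $\|C\|_{L^2(dk\,dp')}\lesssim1$.

We use the following form of Schur's test. Let $\Psi_z$ be phases indexed by $z\in\mathbb R^d$, with $d\le4$. Assume that the gradient of $\Psi_z-\Psi_{z'}$ has size $\gtrsim\Lambda^{-3}|z-z'|$, and that its derivatives are $O(|z-z'|)$. Five integrations by parts bound the Gram kernel by $\Lambda^C\langle z-z'\rangle^{-5}$. So $C\mapsto\int e^{i\Psi_z}\mathsf a\,C(z)\,dz$ has $L^2$ norm $\lessapprox1$.

*Fixed time.* For fixed $t$ and $p'$, this test applies with $z=k$. Integrating in $p'$ gives $\|F(t)\|_{L^2}\lessapprox1$, for any amplitude of the above type.

*The region $|k|\ge1/h$.* Here $|\nabla_x\Psi|\gtrsim1/h$. We can therefore write $F=h\operatorname{div}F_1+hF_2$, with $F_1,F_2$ of the same type as $F$. This region contributes $\lessapprox hK$.

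*Opposite signs, $|k|\le1/h$.* Here $|\partial_t\Psi|\ge2/h$, so $F=h\partial_tF_3+hF_4$. After multiplication by $1_I$ and averaging, this contributes $\lessapprox h/\ell_K=(hK)^{1/2}$.

*Equal signs, $|k|\sim L\le1/h$.* We take $\iota=\iota'=+$, the other case being symmetric. Cover the shell $|k|\sim L$ by $O(\Lambda^9)$ cubes of side $c\Lambda^{-3}L$. For each cube, choose the first axis in the direction of its center.

Fix $p'_2,p'_3$ and let $z=(k,Lp_1')$. We have

$$
\nabla_x\Psi=\int_0^1(k\cdot\nabla_p)\pi_+(p'+rhk)\,dr,\qquad\partial_t\Psi=-\int_0^1k\cdot\nabla_p\langle\pi_+\rangle(p'+rhk)\,dr .
$$

Moreover, $\nabla_p\pi_+=I+O(\tau)$ and $\nabla_p^2\pi_+=O(\tau)$. The strict convexity of $\langle\cdot\rangle$ then gives

$$
\nabla_k\nabla_x\Psi=I+O(\tau),\quad\partial_{z_4}\nabla_x\Psi=O(\tau),\quad\nabla_k\partial_t\Psi=O(1),\quad-\partial_{z_4}\partial_t\Psi\gtrsim\Lambda^{-3}.
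$$

Integrating along segments, we get $|\partial(\Psi_z-\Psi_{z'})|\gtrsim\Lambda^{-3}|z-z'|$ when $c$ is small. The higher derivatives are $O(|z-z'|)$. So Schur's test applies in spacetime.

Since $dz=L\,dk\,dp_1'$, integrating in $p_2',p_3'$ gives

$$
\|F_L\|_{L^2_{t,x}}\lessapprox L^{-1/2}.
$$

The function $L^{-1}\nabla F_L$ is of the same type. Hence $\|P_KF_L\|_{L^2_{t,x}}\lessapprox\min(1,L/K)L^{-1/2}$. The same argument with the fixed-time bound shows that the region $|k|\le1$ contributes $\lessapprox K^{-1}$. Summing over $L$ gives $K^{-1/2}$. ∎

### 8.4 Probabilistic inequalities

Let the $g_j$ be independent and uniform on the unit circle. We use three standard facts.

*Moments of chaoses* [PG]. For $2\le q<\infty$,

$$
\Big\|\sum_jg_jc_j\Big\|_{L^q}\lesssim_q\|c\|_{\ell^2},\qquad\Big\|\sum_{i\ne j}\bar g_ig_jm_{ij}\Big\|_{L^q}\lesssim_q\Big\|\sum_{i\ne j}\bar g_ig_jm_{ij}\Big\|_{L^2}\le\|m\|_{HS}.\tag{8.3}
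$$

*Non-commutative Khintchine inequality* [Lu]. For $2\le q<\infty$, with $S^q$ the Schatten class,

$$
\Big(\mathbb E\Big\|\sum g_j\mathsf A_j\Big\|_{S^q}^q\Big)^{1/q}\lesssim_q\Big\|\Big(\sum\mathsf A_j^*\mathsf A_j\Big)^{1/2}\Big\|_{S^q}+\Big\|\Big(\sum\mathsf A_j\mathsf A_j^*\Big)^{1/2}\Big\|_{S^q}.\tag{8.4}
$$

*Concentration* [Le, Chapter 5]. The logarithmic Sobolev inequality on the circle tensorizes. Consequently, with constants independent of the number of phases,

$$
\mathbb P(\mathcal G)\ge\tfrac12\quad\Longrightarrow\quad\mathbb P\big(\operatorname{dist}_{\ell^2}(g,\mathcal G)\ge r\big)\le Ce^{-cr^2}.\tag{8.5}
$$
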